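\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\textit{(\roman*)}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\dW}{\dot{\mathrm{W}}}
\newcommand{\dH}{\dot{\mathrm{H}}}
\newcommand{\Ext}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Capa}{Cap}
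\DeclareMathOperator{\diam}{diam}

\title{Homogeneous Sobolev extension domains\\ and their characterization by capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the domains of $\R^n$ from which first order Sobolev functions can be extended with homogeneous estimates. For all $n\ge2$ and $1<p<+\infty$, a domain is a $\dW^{1,p}$-extension domain if and only if the $p$-capacity of any two continua relative to the domain is comparable to their $p$-capacity in $\R^n$. Thus extension domains are exactly the $p$-quasiextremal distance domains. No assumption is made on the boundary or on the topology, and the analogous result holds for $\W^{1,p}$. The main case is $p<n$, where extension domains need not support a Poincar\'e inequality. We also prove that the extension property of a bounded domain passes to slightly larger exponents, and that scalar extension implies extension with values in any Banach space.
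\end{abstract}

\tableofcontents

\section{Introduction}

We give in this paper a necessary and sufficient condition for a domain $\Omega\subset\R^n$, that is, a non-empty connected open set, to admit an extension operator $\Ext$ such that
\begin{equation}\label{eq:hom}
\|\nabla\Ext u\|_{\Lp^p(\R^n)}\le C\|\nabla u\|_{\Lp^p(\Omega)} .
\end{equation}
The condition involves only pairs of continua in $\Omega$, and it applies in every dimension and for every $1<p<+\infty$. The results are stated in Subsection~\ref{sec:results}. The strategy, and what it owes to earlier work, is described in Subsection~\ref{sec:strategy}.

\subsection{Extension operators with homogeneous estimates}

Set $\dW^{1,p}(\Omega):=\{u\in\W^{1,1}_{\rm loc}(\Omega)\,|\,\nabla u\in\Lp^p(\Omega)\}$. We call $\Omega$ a \emph{$\dW^{1,p}$-extension domain} if every element of this space is the restriction of an element of $\dW^{1,p}(\R^n)$, and similarly for $\W^{1,p}$.

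The estimate \eqref{eq:hom} is what allows one to transfer the theory of homogeneous function spaces from $\R^n$ to a domain. Gaudin \cite{Ga} carries out this transfer on special Lipschitz domains, starting from Stein's operator \cite{St}. He points out that few classes of domains are known to allow it, since cut-off functions destroy homogeneity. This leads to the classical problem of describing all extension domains. The following is known.
\begin{itemize}
\item \textbf{Sufficient conditions.} Jones \cite{Jo} proved that $(\eps,\infty)$-domains satisfy \eqref{eq:hom}. The converse is false.
\item \textbf{Simply connected planar domains.} Geometric characterizations are due to Vodop'yanov, Gol'dshtein and Latfullin \cite{VGL} and Jones \cite{Jo} for $p=2$, to Shvartsman \cite{Sh} for $p>2$, and to Koskela, Rajala and Zhang \cite{KRZ} for $p<2$.
\item \textbf{Functional criteria.} Haj{\l}asz, Koskela and Tuominen \cite{HKT} showed that $\W^{1,p}$-extendability amounts to a measure density condition together with a pointwise inequality for all Sobolev functions on $\Omega$. Recent work relating extendability to functional inequalities includes \cite{FKM,MM}.
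\item \textbf{Functions of bounded variation.} Burago and Maz'ya \cite{BM} characterized the extension domains by a condition on sets, which compares perimeters in $\Omega$ and in $\R^n$.
\end{itemize}
For $p>1$, the substitute for perimeter is capacity. Given disjoint compact sets $E,F\subset\Omega$, let
\[
\capa_p(E,F;\Omega):=\inf\Big\{\int_\Omega|\nabla v|^p\,\Big|\,v\in\mathrm{C}^0(\Omega)\cap\dW^{1,p}(\Omega),\ v\le0\text{ on }E,\ v\ge1\text{ on }F\Big\}.
\]
This is also the $p$-modulus of the family of curves joining $E$ to $F$ in $\Omega$, see \cite{He}. One calls $\Omega$ a \emph{$p$-quasiextremal distance domain} ($p$-QED) if, for some $K\ge1$,
\begin{equation}\label{eq:QED}\tag{QED}
\capa_p(E,F;\R^n)\le K\capa_p(E,F;\Omega)\quad\text{for all disjoint continua }E,F\subset\Omega .
\end{equation}
These domains were introduced by Gehring and Martio \cite{GM} for $p=n$, and studied for general $p$ by Koskela \cite{Ko90}. It is well known, and easy, that extension domains satisfy \eqref{eq:QED}. To our knowledge, the converse has remained open for $1<p<n$.

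The threshold $p=n$ is significant. For $p\ge n$, extendability is equivalent to measure density together with a weak Poincar\'e inequality, see \cite{GIZ}, and Poincar\'e inequalities can be derived from capacity bounds as in \cite{HK}. For $p<n$ this route is closed. A bounded domain that coincides with the double cone $\{|x_n|>|x'|\}$ near the origin, and is Lipschitz elsewhere, is an extension domain for $p<n$. Yet it is disconnected in every small ball centered at the origin.

\subsection{Main results}\label{sec:results}

\textbf{The main goal of this paper} is to prove the converse.

\begin{theorem}\label{thm:main}
Let $n\ge2$, $p\in(1,+\infty)$, and let $\Omega\subset\R^n$ be a domain. The following are equivalent:
\begin{enumerate}
\item $\Omega$ is a $\dW^{1,p}$-extension domain;
\item there is a linear extension operator $\Ext:\dW^{1,p}(\Omega)\to\dW^{1,p}(\R^n)$ satisfying \eqref{eq:hom};
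\item $\Omega$ is a $p$-QED domain;
\item there is $K\ge1$ such that, for all disjoint continua $E,F\subset\Omega$,
\begin{equation}\label{eq:iso}
\frac{\min(|E|,|F|)^{1-\frac1n}}{\diam(E\cup F)^{p-1}}+\int_E\int_F\frac{\mathrm{d}x\,\mathrm{d}y}{|x-y|^{n+p}}\le K\capa_p(E,F;\Omega).
\end{equation}
\end{enumerate}
The constants in (ii)--(iv) depend only on each other and on $n,p$. The operator $\Ext$ is given by Definition~\ref{def:E} and depends only on $\Omega$.
\end{theorem}

For the inhomogeneous spaces, define $\Capa_p$ in the same way as $\capa_p$, with $\int_\Omega(|v|^p+|\nabla v|^p)$ in place of $\int_\Omega|\nabla v|^p$.

\begin{theorem}\label{thm:inhom}
Let $n\ge2$ and $p\in(1,+\infty)$. A domain $\Omega\subset\R^n$ is a $\W^{1,p}$-extension domain if and only if there is $K\ge1$ such that $\Capa_p(E,F;\R^n)\le K\Capa_p(E,F;\Omega)$ for all disjoint continua $E,F\subset\Omega$.
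\end{theorem}

The proof shows that the extension property improves by itself in two ways.

\begin{theorem}\label{thm:improve}
Let $p\in(1,+\infty)$, and let $\Omega$ be a $\dW^{1,p}$-extension domain.
\begin{enumerate}
\item There are $\eta_0,C>0$ such that, whenever $|q-p|<\eta_0$,
\[
\|\nabla\Ext u\|_{\Lp^q(\R^n)}\le C\|\nabla u\|_{\Lp^q(\Omega)},\qquad u\in\dW^{1,p}(\Omega)\cap\dW^{1,q}(\Omega).
\]
In particular, if $\Omega$ is bounded, it is a $\dW^{1,q}$-extension domain for all $q\in[p,p+\eta_0)$. For $q\in(p-\eta_0,p)$, it is one if and only if $\dW^{1,p}(\Omega)$ is dense in $\dW^{1,q}(\Omega)$.
\item Let $X$ be a real Banach space, $u\in\Lp^1_{\rm loc}(\Omega,X)$ and $h\in\Lp^p(\Omega)$. Assume that $\langle\xi,u\rangle\in\dW^{1,p}(\Omega)$ and $|\nabla\langle\xi,u\rangle|\le h$ a.e., for every $\xi$ in the unit ball of $X'$. Then $\Ext u$ has the same property on $\R^n$, with a function $\tilde h$ such that $\|\tilde h\|_{\Lp^p(\R^n)}\le C\|h\|_{\Lp^p(\Omega)}$.
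\end{enumerate}
The constants depend only on $n$, $p$ and the constant in \eqref{eq:QED}.
\end{theorem}

Banach-valued extension was obtained in \cite{GIZ} in the presence of a Poincar\'e inequality, hence for $p\ge n$. A consequence for the spaces of \cite{Ga} is given in Corollary~\ref{cor:Gaudin}.

\subsection{Description of the strategy}\label{sec:strategy}

A capacity sees one jump of a function at a time, whereas the energy of an extension adds up jumps of all sizes. We bridge this gap in three stages.

First, we replace the missing Poincar\'e inequality. In a ball where $u$ has little energy, $u$ need not be nearly constant. However, it is nearly constant on each of a bounded number of large connected sets, which we call \emph{sheets}. The two halves of the double cone are the model case.

Second, we count the cubes that meet two sheets carrying different values. They obey two packing estimates. They are concentrated near a set of codimension larger than $p$ (Lemma~\ref{lem:count}), and each of them lies next to a ball of comparable size in $\R^n\setminus\Omega$ (Lemma~\ref{lem:hole}). A stopping time argument combines the two and shows that $u$ is $\lambda$-Lipschitz outside a set of measure $C\lambda^{-p}\|\nabla u\|_p^p$. These two stages are the core of the paper.

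Third, we upgrade this weak-type estimate to a strong one. Here we borrow from Keith and Zhong \cite{KZ} the idea of averaging Lipschitz truncations, see also \cite{KLVZ}. We truncate from below as well as from above, which removes the need for a local inequality.

Several other ingredients are classical. The lower bounds on measures use De~Giorgi's iteration, in the spirit of \cite{Ko90,HKT}. The bound for the double integral in \eqref{eq:iso} is Nguyen's argument \cite{Ng}. The operator $\Ext$ is a variant of the Whitney-type operators used in \cite{HKT}. Lemma~\ref{lem:count} is related to the dimension bound of \cite{GRT} for two-sided boundary points of extension domains.

\subsection{Notations, definitions, and review of usual concepts}

Throughout, $n\ge2$, $1<p<+\infty$, $D:=\diam\Omega\in(0,+\infty]$, and $d(x):=\operatorname{dist}(x,\Omega)$. A continuum is a non-empty compact connected set. A dyadic cube $Q$ has side $\ell(Q)$, and $aQ$ is its concentric dilate. We denote by $M$ the uncentered maximal operator over cubes. Functions on $\Omega$ are extended by zero when $M$ is applied to them. For $H\subset\R^n\times\R^n$, we set
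\[
\I(H):=\iint_H\frac{\mathrm{d}z\,\mathrm{d}z'}{|z-z'|^{n+p}}.
\]
The symbol $\lesssim$ hides constants that depend only on $n$, $p$ and $K$.

For maps $u=(u^1,\dots,u^N)$ with values in $\R^N$, we use the norms $|u|:=\max_\alpha|u^\alpha|$ and $|\nabla u|:=\max_\alpha|\nabla u^\alpha|$. \emph{No constant will depend on $N$.} By McShane's lemma, applied to each component, a $\lambda$-Lipschitz map from a subset of $\R^n$ to $\R^N$ has a $\lambda$-Lipschitz extension to $\R^n$.

We use freely that $\dW^{1,p}(\Omega)/\R$ is a Banach space, and that two Sobolev functions have the same gradient a.e.\ on the set where they agree. We also use the Meyers--Serrin theorem: for $u\in\dW^{1,p}(\Omega)$, there are $v\in\mathrm{C}^\infty(\Omega)$ with $\|u-v\|_{\W^{1,p}(\Omega)}$ arbitrarily small. See \cite{Ma} for these facts.

Finally, let $v\ge0$ be a continuous element of $\dW^{1,p}(\Omega)$, and let $G$ be a connected component of $\{v>0\}$. Then $\one_Gv$ is a continuous element of $\dW^{1,p}(\Omega)$, with gradient $\one_G\nabla v$. Indeed, for $s>0$, the function $\one_G(v-s)_+$ coincides locally with either $0$ or $(v-s)_+$, and one lets $s\to0$.

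\section{Capacities, measure density and the extension operator}\label{sec:prelim}

\subsection{The necessary conditions}

\begin{proposition}\label{prop:nec}
In Theorem~\ref{thm:main}, one has (ii)$\Rightarrow$(i)$\Rightarrow$(iii)$\Rightarrow$(iv).
\end{proposition}

\begin{proof}
\textbf{Step 1:} The first implication is trivial. Assume \textit{(i)}. By the open mapping theorem, each $v\in\dW^{1,p}(\Omega)$ has an extension $U$ with $\|\nabla U\|_p\le C\|\nabla v\|_p$. If $v$ is admissible for $\capa_p(E,F;\Omega)$, the mollifications of $U$ converge to $v$ uniformly on $E\cup F$. This gives \textit{(iii)}.

\textbf{Step 2:} Let $U$ be admissible for $\capa_p(E,F;\R^n)$. It suffices to bound the left-hand side of \eqref{eq:iso} by $C_{n,p}\|\nabla U\|_p^p$. Let $B\supset E\cup F$ be a closed ball of radius $r:=\diam(E\cup F)$, and let $U_B$ be the mean of $U$ on $B$. Then $|U-U_B|\ge1/2$ on $E$ or on $F$. The Sobolev--Poincar\'e inequality with exponent $pn/(n-1)$ yields
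\[
\big(r^{-n}\min(|E|,|F|)\big)^{1-\frac1n}\le C_{n,p}\,r^{p-n}\|\nabla U\|_p^p,
\]
which handles the first term.

For the second, put $f:=M|\nabla U|$ and recall that $|U(x)-U(y)|\le C_n|x-y|(f(x)+f(y))$, see \cite{Ha}. Hence each $(x,y)\in E\times F$ satisfies $2C_n|x-y|f(x)\ge1$ or $2C_n|x-y|f(y)\ge1$. Integrating first in $y$, respectively in $x$, we get $\I(E\times F)\le C_{n,p}\|f\|_p^p$. The maximal theorem concludes.
\end{proof}

\textbf{From now on, and until the end of Section~\ref{sec:strong}, we assume \eqref{eq:iso}.} A connected open set is an increasing union of continua. So if $E,F\subset\Omega$ are connected open sets, $r\ge\diam(E\cup F)$, and $v\in\dW^{1,p}(\Omega)$ is continuous with $v\le0$ on one of the two sets and $v\ge1$ on the other, then
\begin{equation}\label{eq:test}
r^{1-p}\min(|E|,|F|)^{1-\frac1n}+\I(E\times F)\le K\int_\Omega|\nabla v|^p .
\end{equation}

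\subsection{Measure density}

For $x\in\Omega$, let $\Omega(x,r)$ be the connected component of $\Omega\cap B(x,r)$ that contains $x$.

\begin{lemma}\label{lem:density}
There is $c_0=c_0(n,p,K)>0$ such that $|\Omega(x,r)|\ge c_0r^n$ for all $x\in\Omega$ and $0<r\le D$. In particular, $|\partial\Omega|=0$.
\end{lemma}

\begin{proof}
We may assume $r\le D/8$. Since $\Omega$ is connected, there is $y\in\Omega$ with $|x-y|=3r$. It suffices to bound from below the smaller of $|\Omega(x,r)|$ and $|\Omega(y,r)|$, so we may assume that it is the first one.

Set $F:=\Omega(y,r)$, $r_j:=(1+2^{-j})r/2$ and $E_j:=\Omega(x,r_j)$. The function
\[
v:=\one_{E_j}\min\Big\{1,\frac{(r_j-|\cdot-x|)_+}{r_j-r_{j+1}}\Big\}
\]
equals $1$ on $E_{j+1}$ and $0$ on $F$. By \eqref{eq:test}, the numbers $a_j:=r^{-n}|E_j|$ satisfy $a_{j+1}\lesssim(2^{jp}a_j)^{n/(n-1)}$. If $a_0$ were smaller than a constant depending on $n,p,K$, this would force $a_j\to0$. That is impossible, because $E_j\supset\Omega(x,r/2)$.

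It follows that no point of $\partial\Omega$ is a density point of $\partial\Omega$, whence $|\partial\Omega|=0$.
\end{proof}

\subsection{Haj{\l}asz gradients and the extension operator}

Following \cite{Ha}, a measurable $g:\Omega\to[0,+\infty]$ is a \emph{Haj{\l}asz gradient} of $u$ if
\[
|u(x)-u(y)|\le|x-y|\,(g(x)+g(y)),\qquad x,y\in\Omega,\ x\neq y .
\]
Null sets play no role, since one may set $g=+\infty$ on them.

\begin{lemma}\label{lem:mazur}
Let $1<q<+\infty$. Assume that $g_i+f_i$ is a Haj{\l}asz gradient of $u$ for each $i$, where $g_i,f_i\ge0$, the sequence $(g_i)$ is bounded in $\Lp^q(\Omega)$, and $f_i\to0$ a.e. Then $u$ has a Haj{\l}asz gradient $g$ with $\|g\|_q\le\limsup_i\|g_i\|_q$.
\end{lemma}

\begin{proof}
Let $g$ be a weak limit point of $(g_i)$. By Mazur's lemma, suitable convex combinations of the tails of $(g_i)$ converge a.e.\ to $g$. The same combinations of the $f_i$ tend to $0$ a.e., and convex combinations of Haj{\l}asz gradients are Haj{\l}asz gradients.
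\end{proof}

\begin{definition}\label{def:E}
Let $u$ be integrable on bounded subsets of $\Omega$. For $\tau\ge0$, and $x\in\R^n$ such that $d_\tau(x):=d(x)+\tau>0$, set
\[
k_\tau(x,y):=\min\Big\{1,\Big(4-\frac{|x-y|}{d_\tau(x)}\Big)_+\Big\},\qquad
\Ext_\tau u(x):=\frac{\int_\Omega k_\tau(x,y)u(y)\,\mathrm{d}y}{\int_\Omega k_\tau(x,y)\,\mathrm{d}y}.
\]
We define $\Ext u:=u$ on $\Omega$, and $\Ext u:=\Ext_0u$ on $\R^n\setminus\overline\Omega$.
\end{definition}

\begin{lemma}\label{lem:E}
Let $1<q<+\infty$, and let $u\in\Lp^1_{\rm loc}(\Omega)$ have a Haj{\l}asz gradient $g\in\Lp^q(\Omega)$. Then $\Ext u\in\dW^{1,q}(\R^n)$, and $|\nabla\Ext u|\lesssim Mg$ almost everywhere.
\end{lemma}

\begin{proof}
The definition of $g$ shows that $u$ is integrable on bounded subsets of $\Omega$. For $\tau>0$, the function $\Ext_\tau u$ is locally Lipschitz on $\R^n$. Where $d_\tau(x)\ge D$, one has $k_\tau(x,\cdot)=1$ on $\Omega$, so $\Ext_\tau u$ is constant on that set.

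Where $d_\tau(x)\le D$, the ball $B(x,3d_\tau(x))$ contains a ball of radius $d_\tau(x)$ centered in $\Omega$. By Lemma~\ref{lem:density}, the denominator is at least $c_0d_\tau(x)^n$. Since $|\nabla_xk_\tau|\le5/d_\tau(x)$, we obtain, with $V:=\Omega\cap B(x,4d_\tau(x))$,
\[
|\nabla\Ext_\tau u(x)|\lesssim d_\tau(x)^{-1-2n}\int_V\int_V|u(y)-u(z)|\,\mathrm{d}y\,\mathrm{d}z\lesssim Mg(x).
\]
As $\tau\to0$, $\Ext_\tau u\to\Ext u$ in $\Lp^1_{\rm loc}(\Omega)$ and pointwise outside $\overline\Omega$. By the Poincar\'e inequality on balls, $\Ext_\tau u$ stays bounded in $\W^{1,q}_{\rm loc}(\R^n)$. As $|\partial\Omega|=0$, we conclude by taking a weak limit.
\end{proof}

It remains to produce Haj{\l}asz gradients from \eqref{eq:iso}. This is the purpose of the next two sections.

\section{Sheets and the weak-type estimate}\label{sec:weak}

In this section, $u\in\dW^{1,p}(\Omega,\R^N)$ is continuous. For $x\in\Omega$, $r>0$ and a dyadic cube $P$, we set
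\begin{gather*}
e(x,r):=\Big(r^{p-n}\int_{\Omega\cap B(x,r)}|\nabla u|^p\Big)^{\frac1p},\qquad \omega(x,r):=\sum_{j\ge0}e(x,2^{-j}r),\\
e(P):=\Big(\ell(P)^{p-n}\int_{\Omega\cap13P}|\nabla u|^p\Big)^{\frac1p}.
\end{gather*}
Note that $\omega(x,r/2)\le\omega(x,r)$, and that
\begin{equation}\label{eq:omegaM}
\omega(x,r)\lesssim r\,\big[M\big(\one_{B(x,r)}|\nabla u|^p\big)(x)\big]^{\frac1p}.
\end{equation}

\subsection{A substitute for the Poincar\'e inequality}

For $t>0$, the \emph{sheet} $S(x,r,t)$ is the connected component containing $x$ of the open set
\[
\{\,y\in\Omega\cap B(x,r)\,|\,|u(y)-u(x)|<t\,\}.
\]
It increases with $r$ and with $t$.

\begin{lemma}\label{lem:sheet}
There are $A\ge1$ and $\sigma>0$, depending on $n,p,K$, such that $|S(x,r,t)|\ge\sigma r^n$ whenever $x\in\Omega$, $0<r\le D$ and $A\omega(x,r)<t$.
\end{lemma}

\begin{proof}
Replacing $r$ by $r/8$, we may assume $r\le D/8$.

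\textbf{Step 1:} Passing from one scale to the next. Let $\rho\le r$ and $s,h>0$, and set $E:=S(x,\rho/2,s)$ and $E':=S(x,\rho,s+h)$. Choose $y\in\Omega$ with $|x-y|=3\rho$, and let $F:=\Omega(y,\rho)$. Lemma~\ref{lem:density} gives $|F|\gtrsim\rho^n\gtrsim|E|$. The function
\[
v:=\one_{E'}\min\Big\{1,\ \Big(2-\frac{2|\cdot-x|}{\rho}\Big)_+,\ \frac{(s+h-|u-u(x)|)_+}{h}\Big\}
\]
equals $1$ on $E$ and $0$ on $F$. By \eqref{eq:test}, for some $C_1=C_1(n,p,K)$,
\[
\Big(\frac{|E|}{(\rho/2)^n}\Big)^{1-\frac1n}\le C_1\Big(\frac{|E'|}{\rho^n}+\frac{e(x,\rho)^p}{h^p}\Big).
\]
Fix $\sigma\le\min(1,|B(0,1)|)$ so small that $2C_1\sigma\le\sigma^{1-1/n}$, and set $A:=\sigma^{-1/p}$. We have shown that
\begin{equation}\label{eq:onestep}
|E|\ge\sigma(\rho/2)^n\ \text{ and }\ h\ge Ae(x,\rho)\quad\Longrightarrow\quad|E'|\ge\sigma\rho^n .
\end{equation}

\textbf{Step 2:} Iteration. Let $2t_0:=t-A\omega(x,r)>0$. By continuity, $S(x,2^{-J}r,t_0)=B(x,2^{-J}r)$ for some $J\ge1$. Starting from $s=t_0$, apply \eqref{eq:onestep} with $\rho=2^{-j}r$ and $h=Ae(x,\rho)+t_0/J$, successively for $j=J-1,\dots,0$. The final value of $s+h$ is at most $t$.
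\end{proof}

For a dyadic cube $P$ with $\ell(P)\le D$ and for $t>0$, we define
\[
G(P,t):=\{\,x\in\Omega\cap9P\,|\,A\omega(x,\ell(P))<t\,\},\qquad
\Sigma(P,t):=\bigcup_{x\in G(P,t)}S(x,\ell(P),t)\subset11P .
\]

\begin{lemma}\label{lem:few}
If $\ell(P)\le D$ and $e(P)\le t$, then the set
\[
H(P,t):=\{\,(z,z')\in\Sigma(P,t)^2\,|\,|u(z)-u(z')|\ge13t\,\}
\]
satisfies $\I(H(P,t))\lesssim\ell(P)^{n-p}$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell(P)$. Among the sheets that make up $\Sigma(P,t)$, choose a maximal disjoint family $(S_i)$. By Lemma~\ref{lem:sheet}, it has at most $11^n/\sigma$ members. Let $\Sigma_i$ be the union of those sheets that meet $S_i$. The sets $\Sigma_i$ are open and connected, they cover $\Sigma(P,t)$, and $u(\Sigma_i)$ has diameter at most $6t$.

Suppose that $\Sigma_i\times\Sigma_j$ contains a point $(z,z')$ of $H(P,t)$. Then $|u-u(z)|\le6t$ on $\Sigma_i$, while $|u-u(z)|\ge7t$ on $\Sigma_j$. Let $0\le\psi\le1$ be equal to $1$ on $11P$ and to $0$ outside $13P$, with $|\nabla\psi|\lesssim1/\ell$. We apply \eqref{eq:test} to
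\[
v:=\psi\min\big\{1,\,t^{-1}(|u-u(z)|-6t)_+\big\},
\]
and obtain $\I(\Sigma_i\times\Sigma_j)\lesssim\ell^{n-p}(1+t^{-p}e(P)^p)\lesssim\ell^{n-p}$. It remains to sum over such pairs $(i,j)$.
\end{proof}

\subsection{Two packing estimates for split cubes}

Let $0<\gamma\le1/(30A)$. Its value will be fixed in Lemma~\ref{lem:hole}.

\begin{definition}\label{def:split}
Let $\eps>0$. A pair $x,y\in\Omega\cap5P$ is said to \emph{$\eps$-split} the dyadic cube $P$ if $\ell(P)\le D$ and
\[
|u(x)-u(y)|\ge\eps,\qquad \max\big\{e(P),\,\omega(x,\ell(P)),\,\omega(y,\ell(P))\big\}\le\gamma\eps .
\]
\end{definition}

In this situation, with $t:=\eps/15$, the sheets $S(x,\ell(P),t)$ and $S(y,\ell(P),t)$ lie in $7P$. Each has measure at least $\sigma\ell(P)^n$, and the values of $u$ on the two differ by more than $13t$.

\begin{lemma}\label{lem:count}
There is $\eta=\eta(n,p,K)>0$ with the following property. Let $T$ be a dyadic cube, $\eps>0$ and $j\ge0$. Let $\mathcal Q$ be a family of dyadic subcubes of $T$ of side $2^{-j}\ell(T)$. Assume that, for each $Q\in\mathcal Q$, one and the same pair $x_Q,y_Q$ $\eps$-splits every dyadic cube $P$ with $Q\subset P\subset T$. Then
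\[
\sum_{Q\in\mathcal Q}|Q|\lesssim2^{-(p+\eta)j}|T| .
\]
\end{lemma}

\begin{proof}
Let $\mathcal F$ consist of the dyadic cubes $P\subset T$ that contain a member of $\mathcal Q$, and let $t:=\eps/15$.

Fix $P\in\mathcal F$. For $R\in\mathcal F$ with $R\subset P$, choose $Q\in\mathcal Q$ inside $R$ and set
\[
H_R:=S(x_Q,\ell(R),t)\times S(y_Q,\ell(R),t).
\]
Since $x_Q,y_Q\in G(P,t)$, we have $H_R\subset H(P,t)\cap(7R)^2$. Moreover $|H_R|\ge\sigma^2\ell(R)^{2n}$. For $z\neq z'$, the sum of $\ell(R)^{-n-p}$ over all dyadic $R$ with $z,z'\in7R$ is $\lesssim|z-z'|^{-n-p}$. Therefore, by Lemma~\ref{lem:few},
\[
\sum_{R\in\mathcal F,\,R\subset P}\ell(R)^{n-p}\lesssim\sum_{R\in\mathcal F,\,R\subset P}\ell(R)^{-n-p}|H_R|\lesssim\I(H(P,t))\lesssim\ell(P)^{n-p}.
\]
Let $C_2\ge2$ be a constant for this inequality. Let $s_i$ be the sum of $\ell(P)^{n-p}$ over the $P\in\mathcal F$ of side $2^{-i}\ell(T)$, and let $\tau_i:=\sum_{k\ge i}s_k$. Then $\tau_i\le C_2s_i$, so that $\tau_{i+1}\le(1-1/C_2)\tau_i$. Defining $\eta$ by $2^{-\eta}=1-1/C_2$, we get $s_j\le C_22^{-\eta j}\ell(T)^{n-p}$. We conclude by multiplying by $(2^{-j}\ell(T))^p$.
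\end{proof}

The next lemma says that two sheets can carry different values only if there is a hole nearby.

\begin{lemma}\label{lem:hole}
One can choose $\gamma$ and $L\ge2$, depending on $n,p,K$, so that the following holds. If a pair $x,y$ $\eps$-splits $P$, then there is $z\in7P$ with $d(z)\ge\ell(P)/L$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell(P)$. For $L\ge2$ to be chosen, set
\[
\rho:=\ell/L,\qquad J:=\lceil7\sqrt n\,L\rceil,\qquad t:=\eps/(15J).
\]
The implicit constants below do not depend on $L$ or $\gamma$. Assume, for a contradiction, that $d<\rho$ on $7P$.

\textbf{Step 1:} The sheets are present everywhere at scale $\rho$. We require $\gamma<1/(15JA)$, so that $e(P)\le t$ and $x,y\in G(P,t)$. By \eqref{eq:omegaM} and the weak-type bound for $M$,
\[
|(\Omega\cap9P)\setminus G(P,t)|\lesssim t^{-p}e(P)^p\ell^n\lesssim(J\gamma)^p\ell^n .
\]
If $\gamma$ is small enough in terms of $L$, this measure is at most $c_0\rho^n/2$. For $z\in7P$, the ball $B(z,2\rho)\subset9P$ contains a ball of radius $\rho$ centered in $\Omega$. Hence Lemma~\ref{lem:density} shows that
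\[
V_z:=\Sigma(P,t)\cap B(z,2\rho)\quad\text{satisfies}\quad|V_z|\ge c_0\rho^n/2,\qquad z\in7P .
\]

\textbf{Step 2:} Large jumps at scale $\rho$ are rare. Let $H$ be the set of $(z,z')\in H(P,t)$ with $|z-z'|\le5\rho$. By Lemma~\ref{lem:few},
\begin{equation}\label{eq:rare}
|H|\le(5\rho)^{n+p}\,\I(H(P,t))\lesssim L^{-p}\rho^n\ell^n .
\end{equation}

\textbf{Step 3:} A random chain. Choose $(a,b)$ uniformly in $S(x,\ell,t)\times S(y,\ell,t)$, and put $z_i:=a+\frac iJ(b-a)\in7P$. Let $\zeta_0:=a$ and $\zeta_J:=b$. Given $(a,b)$, choose $\zeta_1,\dots,\zeta_{J-1}$ independently, with $\zeta_i$ uniform in $V_{z_i}$. All these points belong to $\Sigma(P,t)$, and $|\zeta_{i+1}-\zeta_i|\le5\rho$. Since
\[
|u(a)-u(b)|\ge\eps-2t\ge13Jt,
\]
at least one pair $(\zeta_i,\zeta_{i+1})$ belongs to $H$.

The independent variables $a$ and $b$ have densities $\lesssim\ell^{-n}$, by Lemma~\ref{lem:sheet}. So does each $z_i$, because $\max(i/J,1-i/J)\ge1/2$. For $0<i<J-1$, the density of $(\zeta_i,\zeta_{i+1})$ at a point $(z,z')$ is therefore
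\[
\lesssim\rho^{-2n}\,\mathbb P(|z_i-z|<2\rho)\lesssim\rho^{-n}\ell^{-n}.
\]
The same bound is immediate for $i=0$ and $i=J-1$. Together with \eqref{eq:rare}, this gives
\[
1\le\sum_{i=0}^{J-1}\mathbb P\big((\zeta_i,\zeta_{i+1})\in H\big)\lesssim JL^{-p}\lesssim L^{1-p}.
\]
Since $p>1$, this is false for large $L$. We fix such an $L$, and then $\gamma$ as in Step 1.
\end{proof}

\subsection{The weak-type estimate}

\begin{proposition}\label{prop:weak}
For every continuous $u\in\dW^{1,p}(\Omega,\R^N)$ and every $\lambda>0$, there is a measurable set $Z\subset\Omega$ such that $|Z|\lesssim\lambda^{-p}\|\nabla u\|_p^p$ and
\[
|u(x)-u(y)|\le\lambda|x-y|,\qquad x,y\in\Omega\setminus Z .
\]
\end{proposition}

\begin{proof}
Set $m:=(M|\nabla u|^p)^{1/p}$, so that $|\{m>\mu\}|\lesssim\mu^{-p}\|\nabla u\|_p^p$ for all $\mu>0$. Let $\delta\in(0,\gamma/2]$ be a small constant, to be chosen in Step 2.

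\textbf{Step 1:} The exceptional set. Let $Z_0:=\{m>c\delta\lambda\}$, where $c=c(n,p)\in(0,1]$ is small. Call a dyadic cube $Q$ \emph{bad} if there are $x,y\in\Omega\setminus Z_0$ with
\[
x\in Q,\qquad\ell(Q)\le|x-y|<2\ell(Q),\qquad|u(x)-u(y)|>\lambda|x-y| .
\]
Let $Z$ be the part in $\Omega$ of the union of $Z_0$ and of all bad cubes. Then $u$ is $\lambda$-Lipschitz on $\Omega\setminus Z$, and it remains to bound the total measure of the bad cubes.

For each bad $Q$, fix a pair $x,y$ as above and set $\eps:=\lambda\ell(Q)$. We have $y\in5Q$, $\ell(Q)\le D$ and $|u(x)-u(y)|\ge\eps$. By \eqref{eq:omegaM}, if $c$ is small enough,
\begin{equation}\label{eq:start}
\max\big\{e(Q),\,\omega(x,\ell(Q)),\,\omega(y,\ell(Q))\big\}\le\delta\eps .
\end{equation}

\textbf{Step 2:} The stopping time. Let $Q_i$ be the $i$-th dyadic ancestor of the bad cube $Q=Q_0$, and let $\ell_i:=\ell(Q_i)$. Call $j\ge0$ \emph{admissible} if
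\[
\ell_j\le D\qquad\text{and}\qquad e(Q_i)\le\frac{\delta\eps}{(1+i)^2}\quad\text{for }0\le i\le j .
\]
By \eqref{eq:start}, $0$ is admissible. Let $j$ be admissible. As $e(x,\ell_i)\le e(Q_i)$, we have
\[
\omega(x,\ell_j)=\omega(x,\ell_0)+\sum_{i=1}^je(x,\ell_i)\le2\delta\eps\le\gamma\eps,
\]
and the same holds for $y$. Thus the pair $x,y$ $\eps$-splits each of $Q_0,\dots,Q_j$. With $t:=\eps/15$, apply \eqref{eq:test} to the sheets $S(x,\ell_j,t)$, $S(y,\ell_j,t)$ and to $v:=(|u-u(x)|-t)/(13t)$. This yields
\begin{equation}\label{eq:global}
\ell_j^{\,n-p}\lesssim\eps^{-p}\|\nabla u\|_p^p .
\end{equation}

We claim that there is a largest admissible index $j(Q)$, and that $\ell_{j(Q)+1}\le D$.
\begin{itemize}
\item Let $D<+\infty$, and suppose that $j$ is admissible with $\ell_j>D/2$. Then $\Omega\subset13Q_j$, so \eqref{eq:global} reads $1\lesssim\eps^{-p}e(Q_j)^p\le\delta^p$. We fix $\delta$ so small that this is false.
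\item Let $D=+\infty$, and suppose that every $j$ is admissible. Lemma~\ref{lem:count}, with $\mathcal Q=\{Q\}$ and $T=Q_j$, gives $2^{-nj}\lesssim2^{-(p+\eta)j}$ for all $j$. Hence $p<n$, and \eqref{eq:global} fails for large $j$.
\end{itemize}
This proves the claim. By maximality, for $j=j(Q)$ we have $e(Q_{j+1})>\delta\eps(j+2)^{-2}$. Since $\eps=\lambda2^{-j-1}\ell_{j+1}$, this implies
\begin{equation}\label{eq:level}
13Q_{j+1}\subset\{m>\mu_j\},\qquad\mu_j:=13^{-n/p}\,\delta\lambda\,2^{-j-1}(j+2)^{-2}.
\end{equation}

\textbf{Step 3:} Summation. Fix $j\ge0$, and let $\mathcal T_j$ be the set of cubes $Q_j$, where $Q$ runs over the bad cubes with $j(Q)=j$. The bad cubes attached in this way to a given $T\in\mathcal T_j$ share the same value $\eps=\lambda2^{-j}\ell(T)$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:sum1}
\sum_{Q\text{ bad},\ j(Q)=j}|Q|\lesssim2^{-(p+\eta)j}\sum_{T\in\mathcal T_j}|T| .
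\end{equation}
The cubes of $\mathcal T_j$ may be nested, and this is where the holes are needed. For $T\in\mathcal T_j$, Lemma~\ref{lem:hole} provides a ball $B_T\subset9T$ of radius $\ell(T)/(2L)$ on which $d\ge\ell(T)/(2L)$. As $T$ meets $\Omega$, we also have $d\lesssim\ell(T)$ on $B_T$. So a point $z$ can belong to $B_T$ only if $z\in9T$ and $\ell(T)$ is comparable to $d(z)$. Consequently, the balls $B_T$ have bounded overlap. By \eqref{eq:level}, they are contained in $\{m>\mu_j\}$. Therefore
\[
\sum_{T\in\mathcal T_j}|T|\lesssim|\{m>\mu_j\}|\lesssim2^{jp}(j+2)^{2p}\lambda^{-p}\|\nabla u\|_p^p .
\]
We insert this in \eqref{eq:sum1} and sum over $j$. The series $\sum_j2^{-\eta j}(j+2)^{2p}$ converges, which ends the proof.
\end{proof}

\section{From the weak-type estimate to the strong one}\label{sec:strong}

We first treat maps that are known to have some Haj{\l}asz gradient in $\Lp^p$. The weight $w$ below is needed only for Theorem~\ref{thm:improve}; on a first reading one may take $w=1$.

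\begin{lemma}\label{lem:KZ}
There is $\eta_1=\eta_1(n,p,K)\in(0,1/2]$ with the following property. Let $w:(0,+\infty)\to(0,+\infty)$ be bounded and bounded away from zero, with
\[
w(t)\le\max(t/s,s/t)^{\eta_1}\,w(s),\qquad s,t>0 .
\]
Set $\Phi(t):=t^pw(t)$ and $\Phi(0):=0$. If $u\in\dW^{1,p}(\Omega,\R^N)$ has a Haj{\l}asz gradient in $\Lp^p(\Omega)$, then it has one such that
\[
\int_\Omega\Phi(g)\lesssim\int_\Omega\Phi(|\nabla u|).
\]
\end{lemma}

\begin{proof}
Let $k\ge1$ be an integer to be chosen, and let $\eta_1:=1/(2k)$. In Steps 1--3, the implicit constants do not depend on $k$.

\textbf{Step 1:} Averaged truncations. Let $g\in\Lp^p(\Omega)$ be any Haj{\l}asz gradient of $u$, and let $G_j:=\{g>2^j\}$ for $j\in\mathbb Z$. Since $\Phi(s)\le(s/t)^{p-1/2}\Phi(t)$ for $s\le t$, we have
\begin{equation}\label{eq:layer}
\sum_j\Phi(2^j)|G_j|\lesssim\int_\Omega\Phi(g),\qquad\sum_j\Phi(2^j)|G_{j+k}|\lesssim2^{-k/2}\int_\Omega\Phi(g).
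\end{equation}
Let $u_j$ be a $2^{j+1}$-Lipschitz map on $\R^n$ that agrees with $u$ on $\Omega\setminus G_j$. Then $\nabla u_j=\nabla u$ a.e.\ on $\Omega\setminus G_j$. In particular, $|\nabla u|\le4g$ a.e. We define the Lipschitz maps
\[
h_j:=\frac1k\sum_{i=k+1}^{2k}(u_{j+i}-u_{j-i}).
\]
For $i\ge1$, almost everywhere on $\Omega$,
\[
|\nabla(u_{j+i}-u_{j-i})|\le\one_{G_{j-i}\setminus G_{j+i}}|\nabla u|+2^{j+i+1}\one_{G_{j+i}}+2^{j-i+1}\one_{G_{j-i}} .
\]
A sum of distinct powers of $2$ is at most twice its largest term. Hence
\begin{equation}\label{eq:hj}
|\nabla h_j|^p\lesssim\one_{G_{j-2k}\setminus G_{j+2k}}|\nabla u|^p+k^{-p}\sum_{|i|\le2k}2^{(j+i)p}\one_{G_{j+i}} .
\end{equation}

\textbf{Step 2:} A new Haj{\l}asz gradient. Let $Z_j$ be the set given by Proposition~\ref{prop:weak} for $h_j$ and $\lambda=2^j$, and let $Y_j:=Z_j\cup G_{j+k}$. On $\Omega\setminus Y_j$, we have $u=u_{j+i}$ for $i>k$, and so
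\[
u=h_j+\frac1k\sum_{i=k+1}^{2k}u_{j-i}.
\]
Thus $u$ is $2^{j+1}$-Lipschitz on $\Omega\setminus Y_j$. It follows that $g':=4\sup_j2^j\one_{Y_j}$ is a Haj{\l}asz gradient of $u$. Indeed, if $\max(g'(x),g'(y))\le2^{j+1}$, then $x,y\notin Y_j$ and $|u(x)-u(y)|\le2^{j+1}|x-y|$.

\textbf{Step 3:} Its size. The weight $w$ varies by a factor at most $2$ between $2^j$ and any point of $[2^{j-2k},2^{j+2k}]$. Each point of $\Omega$ lies in at most $4k$ of the sets $G_{j-2k}\setminus G_{j+2k}$. So Proposition~\ref{prop:weak}, \eqref{eq:hj} and \eqref{eq:layer} give
\[
\sum_j\Phi(2^j)|Z_j|\lesssim\sum_jw(2^j)\|\nabla h_j\|_p^p\lesssim k\int_{\{g>0\}}|\nabla u|^pw(g)+k^{1-p}\int_\Omega\Phi(g).
\]
Using \eqref{eq:layer} once more,
\[
\int_\Omega\Phi(g')\lesssim\sum_j\Phi(2^j)|Y_j|\lesssim k\int_{\{g>0\}}|\nabla u|^pw(g)+\big(k^{1-p}+2^{-k/2}\big)\int_\Omega\Phi(g).
\]

\textbf{Step 4:} Absorption. For $0<\theta<1$, we have $|\nabla u|^pw(g)\le\theta^p\Phi(g)+C_\theta\Phi(|\nabla u|)$ a.e.\ on $\{g>0\}$. This is clear where $|\nabla u|\le\theta g$, and elsewhere it follows from $\theta g<|\nabla u|\le4g$. Choosing first $k$ large and then $\theta$ small, we obtain
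\[
\int_\Omega\Phi(g')\le\frac12\int_\Omega\Phi(g)+C\int_\Omega\Phi(|\nabla u|).
\]
The infimum of $\int\Phi(g)$ over all Haj{\l}asz gradients is finite by assumption, so it is at most $2C\int\Phi(|\nabla u|)$. If the latter vanishes, then $u$ is constant and $g=0$ will do.
\end{proof}

\begin{proposition}\label{prop:strong}
Every $u\in\dW^{1,p}(\Omega,\R^N)$ has a Haj{\l}asz gradient $g$ with $\|g\|_p\lesssim\|\nabla u\|_p$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} Let $u$ be continuous. For $j\in\mathbb Z$, let $Z_j$ be given by Proposition~\ref{prop:weak} with $\lambda=2^j$. Let $u_j$ be a $2^j$-Lipschitz map that agrees with $u$ on $\Omega\setminus Z_j$. Then
\[
\|\nabla u_j\|_{\Lp^p(\Omega)}^p\le\|\nabla u\|_p^p+2^{jp}|Z_j|\lesssim\|\nabla u\|_p^p .
\]
For $j\ge1$, the map $u_j-u_{-j}$ has the Haj{\l}asz gradient $2^{j+1}\one_{Z_j\cup Z_{-j}}\in\Lp^p(\Omega)$. By Lemma~\ref{lem:KZ} with $w=1$, it has one, say $g_j$, with $\|g_j\|_p\lesssim\|\nabla u\|_p$.

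Let $f_j:=2^{-j}$ on $\Omega\setminus Z_j$ and $f_j:=+\infty$ on $Z_j$. Then $g_j+f_j$ is a Haj{\l}asz gradient of $u$. Since $\sum_{j\ge1}|Z_j|<+\infty$, we have $f_j\to0$ a.e., and Lemma~\ref{lem:mazur} applies.

\textbf{Step 2:} In general, the Meyers--Serrin theorem allows us to write $u=\sum_iv_i$ a.e., with $v_i$ smooth in $\Omega$ and $\sum_i\|\nabla v_i\|_p\le2\|\nabla u\|_p$. We add up the Haj{\l}asz gradients of the $v_i$.
\end{proof}

\section{The extension theorem and related results}

\subsection{The homogeneous case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:nec}, only \textit{(iv)}$\Rightarrow$\textit{(ii)} remains. It follows from Proposition~\ref{prop:strong}, Lemma~\ref{lem:E} and the maximal theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:improve}]
By Theorem~\ref{thm:main}, \eqref{eq:iso} holds.

\textbf{Step 1:} Point \textit{(i)}. Let $\eta_0:=\min(\eta_1,(p-1)/2)$ and $|q-p|<\eta_0$. The case $q=p$ is known, so let $q\neq p$. For $b>1$, consider the weight
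\[
w_b(t):=\big(\min\{b,\max\{t,1/b\}\}\big)^{q-p}\le t^{q-p}+b^{-|q-p|}.
\]
By Proposition~\ref{prop:strong} and Lemma~\ref{lem:KZ}, $u$ has a Haj{\l}asz gradient $g_b$ such that
\[
\int_\Omega g_b^p\,w_b(g_b)\lesssim\|\nabla u\|_q^q+b^{-|q-p|}\|\nabla u\|_p^p .
\]
The left-hand side dominates the integral of $g_b^q$ over $\{1/b\le g_b\le b\}$. It also dominates $b^{q-1}$ times the integral of $g_b$ over $\{g_b>b\}$. Hence $g_b\one_{\{g_b>b\}}$ and $g_b\one_{\{g_b<1/b\}}$ tend to $0$ a.e.\ along a sequence $b\to+\infty$. By Lemma~\ref{lem:mazur}, $u$ has a Haj{\l}asz gradient with $\|g\|_q\lesssim\|\nabla u\|_q$, and Lemma~\ref{lem:E} gives the estimate.

Now let $\Omega$ be bounded. If $q\ge p$, then $\dW^{1,q}(\Omega)\subset\dW^{1,p}(\Omega)$, and we are done. If $q<p$ and $\dW^{1,p}(\Omega)$ is dense in $\dW^{1,q}(\Omega)$, the operator $\Ext$ extends by continuity, modulo constants. Conversely, if $\Omega$ is a $\dW^{1,q}$-extension domain, the restrictions of smooth functions on $\R^n$ are dense in $\dW^{1,q}(\Omega)$, and they belong to $\dW^{1,p}(\Omega)$.

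\textbf{Step 2:} Point \textit{(ii)}. Up to a null set, $u$ takes its values in a separable subspace of $X$. Choose a sequence $(\xi_\alpha)$ in the unit ball of $X'$ that is norming for this subspace. By Proposition~\ref{prop:strong}, the map $(\langle\xi_\alpha,u\rangle)_{\alpha\le N}$ has a Haj{\l}asz gradient $g_N$ with $\|g_N\|_p\lesssim\|h\|_p$, uniformly in $N$. As in Lemma~\ref{lem:mazur}, a weak limit point $g$ of $(g_N)$ is a Haj{\l}asz gradient of every $\langle\xi_\alpha,u\rangle$, hence of $u$ for the norm of $X$. So $\Ext u$ is well defined by Bochner integrals. Lemma~\ref{lem:E} then gives $|\nabla\langle\xi,\Ext u\rangle|\lesssim Mg$ for all $\|\xi\|\le1$.
\end{proof}

We now return to the spaces of \cite{Ga}. There, homogeneous spaces on $\R^n$ are realized inside a subspace $\mathcal S'_h$ of tempered distributions, which contains $\Lp^p$ and is stable under uniform limits. Spaces on $\Omega$ are defined by restriction, with the quotient norm. We use the following facts on $\R^n$ from \cite[Subsection~2.1]{Ga}:
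\[
\dH^{1,p}=\dW^{1,p}\cap\mathcal S'_h\subset\Lp^p+\mathrm{C}^0_0,\qquad(\Lp^p,\dH^{1,p})_{s,q}=\dot{\mathrm B}^s_{p,q}.
\]

\begin{corollary}\label{cor:Gaudin}
Let $\Omega$ be an unbounded $p$-QED domain, $s\in(0,1)$ and $q\in[1,+\infty]$. Then $\|\nabla\cdot\|_{\Lp^p(\Omega)}$ is an equivalent norm on $\dH^{1,p}(\Omega)$, the operator $\Ext$ is bounded from $\dot{\mathrm B}^s_{p,q}(\Omega)$ to $\dot{\mathrm B}^s_{p,q}(\R^n)$, and
\[
(\Lp^p(\Omega),\dH^{1,p}(\Omega))_{s,q}=\dot{\mathrm B}^s_{p,q}(\Omega).
\]
\end{corollary}

\begin{proof}
Since $D=+\infty$, Lemma~\ref{lem:density} gives $|\Ext u|\lesssim Mu$, so $\Ext$ is bounded on $\Lp^p$. It is also a contraction on $\Lp^\infty$. As $\mathrm{C}^0_c$ is dense in $\mathrm{C}^0_0$, the operator $\Ext$ maps restrictions of elements of $\Lp^p+\mathrm{C}^0_0$ into $\mathcal S'_h$. By Theorem~\ref{thm:main}, it maps $\dH^{1,p}(\Omega)$ into $\dH^{1,p}(\R^n)$ and satisfies \eqref{eq:hom}. This gives the equivalence of norms. Thus $\Ext$ and the restriction to $\Omega$ are both bounded between the two interpolation couples, and the remaining claims follow by comparing $K$-functionals.
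\end{proof}

\subsection{The inhomogeneous case}

\begin{proof}[Proof of Theorem~\ref{thm:inhom}]
Necessity follows as in Step 1 of Proposition~\ref{prop:nec}. Conversely, assume the comparison of capacities. We go through the previous proof with $D_0:=\min(1,D)$ in place of $D$, and allow the constants to depend on $D_0$. All maps are now taken in $\W^{1,p}(\Omega)$.

\textbf{Step 1:} The local lemmas. Since $\capa_p\le\Capa_p$, Step 2 of Proposition~\ref{prop:nec} gives \eqref{eq:test} with $C\int_\Omega(|v|^p+|\nabla v|^p)$ on the right-hand side. In Lemmas~\ref{lem:density}, \ref{lem:sheet} and \ref{lem:few}, the test function satisfies $0\le v\le1$ and is cut off at a scale $r\le D_0$. The bound used there for $\|\nabla v\|_p^p$ already dominates $r^{-p}|\{v\neq0\}|\ge\|v\|_p^p$. So these lemmas hold unchanged at scales at most $D_0$, and so do Lemmas~\ref{lem:count} and \ref{lem:hole}.

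\textbf{Step 2:} The weak-type estimate. In the proof of Proposition~\ref{prop:weak}, define $e$, $\omega$ and $m$ with $|u|+|\nabla u|$ in place of $|\nabla u|$. This only increases them, so the lemmas still apply. Require also $\delta\le D_0/2$. Outside $Z_0$ we have $|u|\le m\le\delta\lambda$, so every bad cube has side at most $D_0$.

The claim in Step 2 of that proof is now obtained without \eqref{eq:global}. If $j$ is admissible, then $|u|\ge\eps/3$ on one of the two sheets, whence $e(Q_j)\gtrsim\ell_j\eps$. For small $\delta$, this rules out $\ell_j>D_0/2$. The rest is unchanged. We obtain a set $Z$ with $|Z|\lesssim\lambda^{-p}\|u\|_{\W^{1,p}}^p$, outside which $u$ is $\lambda$-Lipschitz and $|u|\le\lambda$.

\textbf{Step 3:} The strong estimate. In Lemma~\ref{lem:KZ}, take $w=1$, and consider only Haj{\l}asz gradients with $g\ge|u|$. Truncate the components of $u_j$ at height $2^{j+1}$, which does not alter $u_j$ on $\Omega\setminus G_j$. Then \eqref{eq:hj} holds with $|h_j|+|\nabla h_j|$ on the left and $|u|+|\nabla u|$ on the right. Replacing $g'$ by $g'+|u|$, we get
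\[
\|g'\|_p^p\lesssim k\|u\|_{\W^{1,p}}^p+(k^{1-p}+2^{-k/2})\|g\|_p^p,
\]
and we absorb as before. In Proposition~\ref{prop:strong}, truncate likewise $u_j$ at height $2^j$, so that $\|u_j\|_{\W^{1,p}(\Omega)}\lesssim\|u\|_{\W^{1,p}(\Omega)}$. It follows that each $u\in\W^{1,p}(\Omega)$ has a Haj{\l}asz gradient with $\|g\|_p\lesssim\|u\|_{\W^{1,p}}$.

\textbf{Step 4:} The extension. On the open set $\{d<D_0/2\}$, the proof of Lemma~\ref{lem:E} gives $\Ext u\in\W^{1,p}_{\rm loc}$, with $|\nabla\Ext u|\lesssim Mg$ and $|\Ext u|\lesssim Mu$. Hence $(1-4d/D_0)_+\,\Ext u$ is an extension of $u$ in $\W^{1,p}(\R^n)$.
\end{proof}

\begin{remark}
We end with some comments on the scope of the results.
\begin{enumerate}
\item Theorem~\ref{thm:main} is false for $p=1$. A planar disk with a slit is an extension domain for functions of bounded variation \cite{KMS}, so mollification shows that it satisfies \eqref{eq:QED} with $p=1$. A function with a jump across the slit has no extension in $\dW^{1,1}(\R^2)$.
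\item The density condition in Theorem~\ref{thm:improve}\,\textit{(i)} is not automatic. For $1<p\le n$, Koskela \cite{Ko99} constructed a compact null set that is removable for $\W^{1,p}$, but not for $\W^{1,q}$ when $q<p$. Its complement in a large ball is an extension domain for $p$, and for no smaller exponent. The double cone shows that one cannot reach all larger exponents either.
\item We do not treat higher order spaces. The double cone shows that, for $p<n$, the answer is different: it is not a $\W^{2,p}$-extension domain when $n/2<p<n$, since an extension would have to be continuous at the vertex.
\end{enumerate}
\end{remark}

\begin{thebibliography}{KLVZ}\footnotesize
\bibitem[BM]{BM} Yu.~D. Burago and V.~G. Maz'ya. \emph{Potential theory and function theory for irregular regions}. Consultants Bureau, New York, 1969.
\bibitem[FKM]{FKM} R.~L. Frank, P.~Koskela and R.~Mishra. Sobolev extensions, interpolation inequalities and consequences. arXiv:2606.17738.
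\bibitem[Ga]{Ga} A.~Gaudin. Homogeneous Sobolev and Besov spaces on special Lipschitz domains and their traces. arXiv:2305.01441.
\bibitem[GIZ]{GIZ} M.~Garc\'ia-Bravo, T.~Ikonen and Z.~Zhu. Extensions and approximations of Banach-valued Sobolev functions. Preprint, 2022.
\bibitem[GM]{GM} F.~W. Gehring and O.~Martio. Quasiextremal distance domains and extension of quasiconformal mappings. \emph{J. Analyse Math.} 45 (1985), 181--206.
\bibitem[GRT]{GRT} M.~Garc\'ia-Bravo, T.~Rajala and J.~Takanen. Two-sided boundary points of Sobolev extension domains on Euclidean spaces. \emph{Potential Anal.} 60 (2024).
\bibitem[Ha]{Ha} P.~Haj{\l}asz. Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996), 403--415.
\bibitem[He]{He} J.~Hesse. A $p$-extremal length and $p$-capacity equality. \emph{Ark. Mat.} 13 (1975), 131--144.
\bibitem[HK]{HK} J.~Heinonen and P.~Koskela. Quasiconformal maps in metric spaces with controlled geometry. \emph{Acta Math.} 181 (1998), 1--61.
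\bibitem[HKT]{HKT} P.~Haj{\l}asz, P.~Koskela and H.~Tuominen. Sobolev embeddings, extensions and measure density condition. \emph{J. Funct. Anal.} 254 (2008), 1217--1234.
\bibitem[Jo]{Jo} P.~W. Jones. Quasiconformal mappings and extendability of functions in Sobolev spaces. \emph{Acta Math.} 147 (1981), 71--88.
\bibitem[KLVZ]{KLVZ} J.~Kinnunen, J.~Lehrb\"ack, A.~V. V\"ah\"akangas and X.~Zhong. Maximal function estimates and self-improvement results for Poincar\'e inequalities. \emph{Manuscripta Math.} 158 (2019), 119--147.
\bibitem[KMS]{KMS} P.~Koskela, M.~Miranda Jr. and N.~Shanmugalingam. Geometric properties of planar $BV$-extension domains. In \emph{Around the research of Vladimir Maz'ya I}, Springer, 2010, 255--272.
\bibitem[Ko90]{Ko90} P.~Koskela. Capacity extension domains. \emph{Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes} 73 (1990).
\bibitem[Ko99]{Ko99} P.~Koskela. Removable sets for Sobolev spaces. \emph{Ark. Mat.} 37 (1999), 291--304.
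\bibitem[KRZ]{KRZ} P.~Koskela, T.~Rajala and Y.~R.-Y. Zhang. A geometric characterization of planar Sobolev extension domains. arXiv:1502.04139.
\bibitem[KZ]{KZ} S.~Keith and X.~Zhong. The Poincar\'e inequality is an open ended condition. \emph{Ann. of Math.} 167 (2008), 575--599.
\bibitem[Ma]{Ma} V.~Maz'ya. \emph{Sobolev spaces with applications to elliptic partial differential equations}. Second edition, Springer, 2011.
\bibitem[MM]{MM} R.~Mishra and K.~Mohanta. How to recognise extension domains. arXiv:2604.23598.
\bibitem[Ng]{Ng} H.-M. Nguyen. Some new characterizations of Sobolev spaces. \emph{J. Funct. Anal.} 237 (2006), 689--720.
\bibitem[Sh]{Sh} P.~Shvartsman. On Sobolev extension domains in $\R^n$. \emph{J. Funct. Anal.} 258 (2010), 2205--2245.
\bibitem[St]{St} E.~M. Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.
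\bibitem[VGL]{VGL} S.~K. Vodop'yanov, V.~M. Gol'dshtein and T.~G. Latfullin. A criterion for the extension of functions of the class $L^1_2$ from unbounded plane domains. \emph{Sibirsk. Mat. Zh.} 20 (1979), 416--419.
\end{thebibliography}

\end{document}
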